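\documentclass[12pt]{amsart}
\usepackage[margin=1.25in]{geometry}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem*{mthma}{Theorem~A}
\newtheorem*{mthmb}{Theorem~B}

\newcommand{\CPb}{\overline{\mathbb{CP}}{}^{2}}
\newcommand{\CP}{{\mathbb{CP}}{}^{2}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathrm{K3}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\eu}{\mathrm{e}}

\begin{document}

\title{Nullhomologous tori are not enough}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that homeomorphic simply-connected $4$--manifolds need not be related by a sequence of surgeries along nullhomologous tori, which answers a question of Stern in the negative. Counterexamples include the spin Lefschetz fibrations $E(2n)$, $n\geq 2$, and occur at every lattice point of the geography plane with $\chi_h\geq 2$ and $c_1^2\leq \chi_h-3$. They are detected by the mod $2$ Donaldson invariants, which we show are unchanged by these surgeries.
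\end{abstract}

\maketitle

\section{Introduction}

Arabadji and Baykur \cite{AB} filled the region below the Noether line with simply-connected spin Lefschetz fibrations, building on the symplectic geography of Gompf \cite{GompfSum}. Results of this kind tell us which topological $4$--manifolds carry interesting smooth structures. The companion problem is to find an operation that leads from one smooth structure to all the others.

The leading candidate has been surgery along a nullhomologous torus. Knot surgery is a composition of such surgeries \cite{FSknot}. They drive the reverse engineering program \cite{FPS}, and they turn small rational surfaces into exotic ones \cite{FSpinwheel}. Stern asked whether any two homeomorphic simply-connected smooth $4$--manifolds are related by a sequence of them \cite{Stern}.

For closed oriented $4$--manifolds with trivial first homology, write $X\sim X'$ if a finite sequence of surgeries along nullhomologous tori leads from $X$ to $X'$. We put no restriction on the surgery coefficients or on the intermediate manifolds. We show that the answer to Stern's question is no:

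\begin{mthma}
In each of the following cases the manifolds are simply-connected and homeomorphic, and no two of them are related by $\sim$.
\begin{itemize}
\item[(i)] For $n\geq 2$ and $m\geq 9n+2$, the manifold $(2n-1)\CP\#\, m\CPb$ and a symplectic $4$--manifold $X_{n,m}$. Here $X_{2,20}=\K\#\CPb$.
\item[(ii)] For $n\geq 2$, the spin Lefschetz fibration $E(2n)$, the connected sum $n\K\#(n-1)(S^2\times S^2)$ and, when $n\geq 3$, a spin symplectic $4$--manifold $Z_n$.
\item[(iii)] For odd $n\geq 3$, the minimal elliptic surfaces $E(n)$ and $E(n)_2$.
\end{itemize}
\end{mthma}

The examples in (i) realize all the lattice points with $\chi_h\geq 2$ and $c_1^2\leq\chi_h-3$. It is essential that the tori are nullhomologous. Baykur and Sunukjian proved that any two homeomorphic simply-connected $4$--manifolds are related by a sequence of surgeries along arbitrary tori \cite{BS}, and the two surfaces in (iii) differ by a single surgery along a fiber. The obstruction behind Theorem~A is the following congruence:

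\begin{mthmb}
Let $X'$ be obtained from $X$ by surgery along a nullhomologous torus, where $H_1(X)=H_1(X')=0$ and $b^+(X)>1$ is odd. Let $w\in H^2(X)$ be a class not divisible by $2$, and let $h_1,\dots,h_d\in H_2(X)$, $d\geq 0$, be classes with every $w\cdot h_i$ even. Under the natural identification of the intersection lattices of $X$ and $X'$, the Donaldson invariants satisfy
\[ D^w_{X'}(h_1\cdots h_d)\equiv D^w_X(h_1\cdots h_d) \pmod 2 . \]
\end{mthmb}

There is no such congruence for the Seiberg--Witten invariants, whose parity is changed by knot surgery. Theorem~B also shows that the twist of the Akbulut cork is not a composition of torus surgeries; see Corollary~\ref{cor:cork}. On the other hand, it gives no obstruction between manifolds whose Donaldson invariants are all even. Witten's formula \cite{Witten} predicts that this is the case whenever $c_1^2\geq \chi_h-1$, and we leave Stern's question open in that range.

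To prove Theorem~B we work on the complement of the torus. Both invariants count points on one closed $1$--manifold of instantons, as in the work of Gompf and Mrowka \cite{GM} and of Morgan and Mrowka \cite{MMelliptic} on logarithmic transforms. When the torus is nullhomologous, this $1$--manifold has a free involution. The two sets of points then become the zeros of a single real function on the quotient. The idea of extracting a parity from the action of $H^1(\,\cdot\,;\Z_2)$ goes back to Casson's work on his invariant \cite{AM}; also see \cite{RS}.

\section{Preliminaries}

We review the background results we use and fix our conventions. All manifolds are smooth, connected and oriented, and coefficients are in $\Z$ unless indicated. We identify $H_2$ and $H^2$ of a closed $4$--manifold by Poincar\'e duality. General references are \cite{GS} for the topology and \cite{DK, KM} for Donaldson invariants.

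\subsection{Surgery along nullhomologous tori} \

Let $T\subset X$ be an embedded nullhomologous torus, and let $N$ be the complement of an open tubular neighborhood of $T$. For a primitive class $\gamma\in H_1(\partial N)$, let $N(\gamma)$ be the result of gluing $T^2\times D^2$ to $N$ so that $\gamma$ bounds a disk. Thus $X=N(\mu)$ for the meridian $\mu$, and a \emph{surgery along $T$} is any other filling $X'=N(\mu')$.

\begin{lemma}\label{lem:top}
Suppose $H_1(X')=0$. Then:
\begin{itemize}
\item[(a)] $H_1(X)=0$, each of $\mu$ and $\mu'$ generates $H_1(N)\cong\Z$, and the core torus of $X'$ is nullhomologous.
\item[(b)] Restriction identifies both $H^2(X)$ and $H^2(X')$ with the kernel of $H^2(N)\to H^2(\partial N)$, compatibly with the intersection forms.
\item[(c)] Every class in $H_2(X)$ is represented by an immersion $\Sigma\to N$ of a closed connected surface which is zero on $H_1$.
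\end{itemize}
\end{lemma}

\begin{proof}
(a) Since $[T]=0$, the linking number with $T$ gives a splitting $H_1(N)\cong H_1(X)\oplus\Z\mu$. The quotient of this group by $\mu'$ is trivial, which gives the first two claims. As $\mu'$ has infinite order in $H_1(N)$, the core torus of $X'$ pairs trivially with $H_2(X')$. So it is nullhomologous.

(b) By (a), the map $H^1(N)\oplus H^1(T^2\times D^2)\to H^1(\partial N)$ is onto for either filling, and every class in $H^2$ of the filling vanishes on $T^2\times D^2$. The claim follows from the Mayer--Vietoris sequence. The classes in the kernel lift to $H^2(N,\partial N)$, so their products are computed in $N$.

(c) Every class in $H_2(X)$ comes from $H_2(N)$, since it is orthogonal to $T$. For the infinite cyclic cover $\tilde N$ we have the exact sequence
\[ H_2(\tilde N)\to H_2(N)\to H_1(\tilde N)\xrightarrow{t-1}H_1(\tilde N)\to H_1(N)\xrightarrow{\cong}\Z . \]
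Thus $t-1$ is a surjective endomorphism of a finitely generated $\Z[t^{\pm1}]$--module, and is therefore injective. So $H_2(\tilde N)\to H_2(N)$ is onto. Represent a lift of the class by a connected surface in $\tilde N$, and project it to $N$ in general position.
\end{proof}

By (a), if a sequence of surgeries along nullhomologous tori ends at a manifold with $H_1=0$, then all of its terms have $H_1=0$, and it can be reversed. Hence $\sim$ is an equivalence relation, and Theorem~B applies at every step when $b^+>1$ is odd.

\subsection{Donaldson invariants} \

Let $X$ be closed, with $H_1(X)=0$ and odd $b^+>1$, so $\chi_h=(1+b^+)/2$. Fix $w\in H^2(X)$. The moduli space of projectively anti-self-dual $U(2)$ connections with $c_1=w$, fixed determinant, and energy $\kappa\in\Z-w^2/4$ has formal dimension
\[ \delta(\kappa)=8\kappa-6\chi_h . \]
The invariant $D_X^w(h_1\cdots h_d)$ is zero unless $\delta(\kappa)=2d$ for some such $\kappa$.

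Suppose that $w$ is odd on an embedded sphere and that every $w\cdot h_i$ is even. Let $U_i$ be a tubular neighborhood of a surface representing $h_i$. Over the space of gauge classes of irreducible connections on $U_i$ there is a line bundle whose first Chern class is Donaldson's class associated to $h_i$. Let $V_i$ be the set of connections whose restriction to $U_i$ is a zero of a generic section. Then $D_X^w(h_1\cdots h_d)$ is the signed number of points of the moduli space in $V_1\cap\dots\cap V_d$. Immersed surfaces serve equally well, with $U_i$ an immersed disk bundle.

If $e$ is the exceptional class of $\hat X=X\#\CPb$ and $z$ is a product of classes in $H_2(X)$, then \cite{MMnote, KM}
\begin{equation}\label{eq:blowup}
D^w_{\hat X}(z)=D^w_X(z),\qquad D^{w+e}_{\hat X}(z)=0,\qquad D^{w+e}_{\hat X}(e\,z)=\pm D^w_X(z).
\end{equation}
The last identity defines the invariant when $w$ is not odd on any sphere. All the invariants vanish for a connected sum of two simply-connected manifolds with $b^+>0$ \cite{DK, KM}.

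\subsection{Instantons on the torus complement} \label{sec:ends} \

Let $N$ be as in Lemma~\ref{lem:top}, with $b^+(X)>1$ odd, and let $w\in H^2(X)$. Attach to $N$ the end $[0,\infty)\times T^3$, with a flat product metric. Fix a line bundle $\Lambda$ with $c_1(\Lambda)=w|_N$, and a connection on it that is trivialized over the end.

An \emph{instanton} is a rank two unitary bundle with a connection $A$ and an identification of its determinant with $\Lambda$, such that the curvature of the $SO(3)$ connection $\ad A$ is anti-self-dual and square integrable. Let $M_\kappa$ be the space of isomorphism classes of instantons of energy $\kappa$. We call $A$ \emph{nonabelian} if the identity component of the holonomy group of $\ad A$ is $SO(3)$. By unique continuation, a nonabelian instanton is irreducible on every open set.

A flat $SU(2)$ connection on $T^3$ has holonomy $\operatorname{diag}(e^{i\theta},e^{-i\theta})$, for a homomorphism $\theta\colon H_1(T^3)\to\R/2\pi\Z$ determined up to sign. Let $R$ be the space of these connections. The complement $R^*$ of the eight central ones is a smooth $3$--manifold. Each primitive class $\gamma$ determines two disjoint surfaces in $R^*$:
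\[ R_\gamma^+=\{\theta(\gamma)=0\},\qquad R_\gamma^-=\{\theta(\gamma)=\pi\}. \]
The first consists of the noncentral flat connections that extend over the $T^2\times D^2$ in $N(\gamma)$.

The analysis we need is the theory of $L^2$ moduli spaces of Morgan, Mrowka and Ruberman \cite{MMR} and Taubes \cite{Taubes}, which is applied to ends modeled on $T^3$ in \cite{GM, MMelliptic}. We use it in the following form.

\begin{thm}[\cite{MMR, Taubes, GM, MMelliptic}]\label{thm:ends}
Every instanton $A$ has energy in $\Z-w^2/4$ and converges along the end to a point $\partial A\in R$. Fix finitely many submanifolds of $R^*$. For a generic metric on $N$, the following hold.
\begin{itemize}
\item[(a)] The nonabelian instantons in $M_\kappa$ with limit in $R^*$ form a smooth manifold of dimension $\delta(\kappa)+1$. On it, $\partial$ is smooth and transverse to the given submanifolds.
\item[(b)] The nonabelian instantons in $M_\kappa$ with central limit lie in a countable union of manifolds of dimension at most $\delta(\kappa)-2$.
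\item[(c)] Any sequence in $M_\kappa$ has a subsequence converging on compact sets, away from $j$ points, to some $A\in M_{\kappa-\ell}$ with $\ell\geq j$. If $\ell=0$, it converges in $M_\kappa$, where $\partial$ is continuous.
\item[(d)] Any sequence of instantons of energy $\kappa$ on $N(\gamma)$, with the length of the neck tending to infinity, has a subsequence converging on $N$ as in the first statement of \textup{(c)}. If $\ell=0$ and $\partial A\in R^*$, then $\partial A\in R^+_\gamma$.
\item[(e)] Let $A$ be as in \textup{(a)}, with $\partial$ transverse to $R_\gamma^+$ at $A$ and $\partial A\in R_\gamma^+$. For all long necks, gluing to flat connections on $T^2\times D^2$ identifies a neighborhood of $A$ in $\partial^{-1}(R_\gamma^+)$ with the part of the moduli space of $N(\gamma)$ close to $A$. This part is regular, and on compact subsets of $N$ the identification tends to the identity in $C^1$.
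\end{itemize}
\end{thm}

We recall where the counts come from. At a central connection, the center manifold $H^1(T^3;\mathfrak{su}(2))$ is the space of real $3\times3$ matrices, and the Chern--Simons function on it is a multiple of the determinant. The gradient flow preserves the differences of the squares of the singular values. The matrices that flow to a critical point form a set of dimension $7$, on which the two smaller singular values agree. Those that flow to the origin form a set of dimension $4$, on which all three agree. This is the codimension $3$ in (b).

In (e) there is no gluing parameter, because the stabilizer $U(1)$ of $\partial A$ extends over $T^2\times D^2$. There is no obstruction, because $b^+(T^2\times D^2)=0$ and a nontrivial flat complex line bundle on $T^2$ is acyclic.

\section{Donaldson invariants modulo two}

In this section we prove Theorem~B. We first construct a closed $1$--manifold $C$ from which the invariants of both $X=N(\mu)$ and $X'=N(\mu')$ can be read off. We then use the double cover of $N$ to define a free involution on $C$.

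\subsection{The setup} \

We may assume that $\mu'\neq\pm\mu$, and that $\delta(\kappa)=2d$ for some $\kappa\in\Z-w^2/4$.

We may also assume that $w$ is odd on an embedded sphere in $N$. Indeed, since $w$ is not divisible by $2$, there is a class $h_0$ with $w\cdot h_0$ odd. Blow up a point of $N$. The class $w+e$ is odd on the exceptional sphere, and even on $e+h_0$ and on $h_1,\dots,h_d$. By \eqref{eq:blowup},
\[ D^{w+e}_{\hat X}\big((e+h_0)\,h_1\cdots h_d\big)=\pm D^w_X(h_1\cdots h_d), \]
and likewise for $X'$. So it suffices to treat the blown-up manifolds. This also shows that the invariants in Theorem~B are integers.

By Lemma~\ref{lem:top}(a), there is a unique nontrivial flat real line bundle $L$ on $N$. Its holonomy is $-1$ along both $\mu$ and $\mu'$.

\begin{lemma}\label{lem:nonabelian}
For a generic metric on $N$, every instanton is nonabelian.
\end{lemma}

\begin{proof}
No $\ad A$ is flat, because $w$ is odd on a sphere. So if $A$ is not nonabelian, the holonomy group of $\ad A$ has identity component $SO(2)$ and lies in $O(2)$. Then the adjoint bundle splits off a flat real line bundle $\lambda$, which is either trivial or $L$. The curvature is a nonzero anti-self-dual $L^2$ harmonic form with coefficients in $\lambda$. Up to a fixed constant, it represents the twisted Euler class of the complementary plane bundle, so its class lies in a countable set independent of the metric.

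If the intersection form with coefficients in $\lambda$ has $b^+_\lambda>0$, then for a generic metric no nonzero class in this set is anti-self-dual \cite{DK, KM, MMR}. For trivial $\lambda$ we have $b^+_\lambda=b^+(X)>0$, and it remains to consider $\lambda=L$.

Since $L$ is nontrivial on $\partial N=T^3$, we have $H^*(\partial N;L)=0$. So the form on $H^2(N;L)$ is nondegenerate. As $H^0(N;L)=H^4(N;L)=0$, its rank is at least $\eu(N)=\eu(X)$. Its signature differs from $\sigma(N)=\sigma(X)$ by the rho invariant of $(T^3,L)$ \cite{APS}. This invariant vanishes, since $-1\colon T^3\to T^3$ reverses the orientation and preserves $L$. Hence $2b^+_L\geq \eu(X)+\sigma(X)=2+2b^+(X)>0$.
\end{proof}

\subsection{A closed one-manifold of instantons} \

Since $\mu$ and $\mu'$ are linearly independent, $R_\mu^{\pm}$ and $R_{\mu'}^{\pm}$ meet in curves. Choose a metric for which Lemma~\ref{lem:nonabelian} holds, and for which Theorem~\ref{thm:ends} holds with respect to these four surfaces and their intersection curves.

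Represent the $h_i$ by immersed surfaces in $N$ as in Lemma~\ref{lem:top}(c). Put them in general position, with $U_i$ so thin that no point of $N$ lies in the images of three of them. Theorem~\ref{thm:ends}(a) and (b), applied to all energies, give countably many manifolds of instantons. Add to this list the preimages under $\partial$ of the surfaces and curves above. By Sard's theorem, we can choose the sections defining the $V_i$ so that every subcollection of the $V_i$ meets every manifold on the list transversally. Set
\[ C=M_\kappa\cap V_1\cap\dots\cap V_d . \]

\begin{lemma}\label{lem:curve}
$C$ is a closed $1$--manifold, possibly empty or disconnected, and $\partial(C)\subset R^*$. The map $\partial|_C$ is transverse to $R_\mu^\pm$ and $R_{\mu'}^\pm$ and misses their intersections. For $\gamma=\mu,\mu'$ we have
\[ D^w_{N(\gamma)}(h_1\cdots h_d)\equiv \#\{A\in C \mid \partial A\in R_\gamma^+\} \pmod 2 . \]
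\end{lemma}

\begin{proof}
The part of $C$ with central limit has dimension at most $(2d-2)-2d<0$, so it is empty. Thus $C$ is a manifold of dimension $(2d+1)-2d=1$. The claims on transversality follow from our choices.

Take a sequence in $C$, and pass to a limit $A\in M_{\kappa-\ell}$ with $j\leq\ell$ bubble points, as in Theorem~\ref{thm:ends}(c). By Lemma~\ref{lem:nonabelian}, $A$ is irreducible on each $U_i$. It lies in $V_i$ unless the image of $U_i$ contains a bubble point, so it lies in at least $d-2j$ of the $V_i$. It therefore belongs to a union of manifolds of dimension at most
\[ (2d+1-8\ell)-2(d-2j)\leq 1-4\ell . \]
This forces $\ell=0$. So the sequence converges in $C$, and $C$ is compact.

Now stretch the neck in $N(\gamma)$, and take a sequence of instantons of energy $\kappa$ in $V_1\cap\dots\cap V_d$. The same count shows that its limit on $N$ has $\ell=0$ and lies in $C$. By Theorem~\ref{thm:ends}(d), this limit lies in the finite set $C\cap\partial^{-1}(R_\gamma^+)$. The count also shows that, for long necks, no ideal instanton on $N(\gamma)$ lies in the closure of the cut-down moduli space. By Theorem~\ref{thm:ends}(e), each point of $C\cap\partial^{-1}(R_\gamma^+)$ gives exactly one transverse point of that moduli space. By Lemma~\ref{lem:top}(b), the glued bundle has $c_1=w$. The congruence follows.
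\end{proof}

\subsection{The involution} \

Tensoring with $L$ changes neither $\ad A$ nor the determinant. So $\iota(A)=A\otimes L$ defines a smooth involution of the moduli space.

\begin{lemma}\label{lem:involution}
The involution $\iota$ preserves $C$ and acts freely on it. On limits, it adds $\pi$ to both $\theta(\mu)$ and $\theta(\mu')$.
\end{lemma}

\begin{proof}
By the choice of surfaces in Lemma~\ref{lem:top}(c), $L$ is trivial as a flat bundle over each $U_i$. So $A$ and $\iota(A)$ have isomorphic restrictions to $U_i$, and $\iota$ preserves $V_i$. The claim on limits holds because $L$ has holonomy $-1$ along $\mu$ and $\mu'$.

Suppose $\iota(A)\cong A$, where $A$ is a connection on the bundle $E$. The isomorphism is a nonzero parallel section of $\operatorname{End}(E)\otimes L$. Its trace is a parallel section of $L\otimes\mathbb{C}$, so it is zero. Thus $\ad A$ has a nonzero parallel section on the double cover of $N$, contradicting Lemma~\ref{lem:nonabelian}.
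\end{proof}

\begin{proof}[Proof of Theorem~B]
Consider the function
\[ F(\theta)=\sin\theta(\mu)\,\sin\theta(\mu') . \]
It is unchanged by $\theta\mapsto-\theta$, so it is a smooth function on $R^*$. Its zero set is the union of the four surfaces $R_\mu^\pm$ and $R_{\mu'}^\pm$. It vanishes to first order at points that lie on only one of them. By Lemma~\ref{lem:curve}, all the zeros of $F\circ\partial$ on $C$ are simple.

By Lemma~\ref{lem:involution}, $\iota$ changes the sign of both factors of $F$. So $F\circ\partial$ descends to a function with simple zeros on the closed $1$--manifold $C/\iota$. Such a function has an even number of zeros.

The involution exchanges $R_\mu^+$ with $R_\mu^-$, and $R_{\mu'}^+$ with $R_{\mu'}^-$. So each zero on $C/\iota$ has exactly one lift to $C$ with limit in $R_\mu^+\cup R_{\mu'}^+$. Therefore
\[ \#\{A\in C\mid\partial A\in R_\mu^+\}+\#\{A\in C\mid\partial A\in R_{\mu'}^+\} \]
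is even. By Lemma~\ref{lem:curve}, this is the congruence we wanted.
\end{proof}

\section{Geography of the counterexamples}

In this section we prove Theorem~A, using only the case $d=0$ of Theorem~B. Put
\[ W(X)=\{w\in H^2(X)\mid w\notin 2H^2(X),\ \ w^2\equiv\chi_h \ (\mathrm{mod}\ 4)\}, \]
and let $q_X(w)\in\Z_2$ be the parity of $D^w_X(1)$ for $w\in W(X)$. If $X\sim X'$, then by Lemma~\ref{lem:top} and Theorem~B there is an isometry of intersection lattices carrying $q_X$ to $q_{X'}$. The connected sums in Theorem~A have $q=0$, since they split into two summands with $b^+>0$.

\subsection{The building blocks} \

By the structure theorem of Kronheimer and Mrowka \cite{KM}, if $X$ has simple type and Donaldson series $\exp(Q/2)\sum_r a_re^{K_r}$, then
\begin{equation}\label{eq:constant}
D^w_X(1)=\sum_r(-1)^{(w^2+K_r\cdot w)/2}\,a_r\qquad\text{for } w\in W(X).
\end{equation}
We use three computations of Fintushel and Stern \cite{FSblowdown}. Here $f$ is the class of a regular fiber.

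For $n\geq2$, the series of $E(n)$ is $\exp(Q/2)\sinh^{n-2}(f)$. When $w\cdot f$ is odd, the signs in \eqref{eq:constant} turn $\sinh$ into $\pm\cosh$. Thus
\begin{equation}\label{eq:En}
q_{E(n)}(w)=1 \ \text{ if } w\cdot f \text{ is odd},\qquad q_{E(n)}(w)=0 \ \text{ if } w\cdot f \text{ is even and } n\geq3 .
\end{equation}
If $s$ is the class of a section, then $s+nf$ has square $n$ and is odd on $f$. So $q_{E(n)}\neq0$.

The series of $E(n)_2$ is $2\exp(Q/2)\sinh^{n-2}(f)\cosh(f/2)$. Here $f$ is divisible by $2$, so the factor $\sinh^{n-2}(f)$ survives the signs in \eqref{eq:constant} for every $w$. Thus $q_{E(n)_2}=0$ for $n\geq3$.

For $n\geq4$, the surface $E(n)$ contains two disjoint copies of the configuration $C_{n-2}$, each containing a section. Let $Y(n)$ be the rational blowdown of one of them. It is simply-connected and symplectic \cite{FSblowdown, Symington}, with $b^+=2n-1$ and $b^-=9n+2$. Its series is
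\[ \tfrac12\exp(Q/2)\big(e^{K}+(-1)^ne^{-K}\big) \]
for a characteristic class $K$. For $w\in W(Y(n))$ we have $K\cdot w\equiv w^2\equiv n \pmod 2$, so \eqref{eq:constant} gives $D^w_{Y(n)}(1)=\pm1$. The intersection form of $Y(n)$ is odd: for even $n$ its signature is odd, and for odd $n$ the second section has odd square. Being odd and indefinite, the form is diagonal, so $W(Y(n))$ is nonempty. Hence $q_{Y(n)}\neq0$.

We also need the product formula for a fiber sum $X=X_1\#_TX_2$ along square zero tori with simply-connected complements, where each $b^+(X_i)>1$ is odd; see \cite{GM}. Suppose $w\in W(X)$ and $w_i\in W(X_i)$ agree on $X_i\setminus T$, and $w\cdot T$ is odd. Then
\begin{equation}\label{eq:sum}
q_X(w)=q_{X_1}(w_1)\,q_{X_2}(w_2).
\end{equation}
In this case the $SO(3)$ bundle on the neck carries a single flat connection. It is nondegenerate, and its stabilizer $\Z_2\times\Z_2$ extends over $T^2\times D^2$. So the instantons on $X_i$ correspond to those on $X_i\setminus T$. The four ways of gluing a pair of these give one instanton for each of the four values of $w$ mod $2$ with the given restrictions and square. Formula \eqref{eq:sum} follows.

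\subsection{The construction} \

\begin{proof}[Proof of Theorem~A]
All the homeomorphisms below come from Freedman's theorem.

(i) Put $Y(2)=\K\#\CPb$ and $Y(3)=E(3)$. For every $n\geq2$, the manifold $Y(n)$ is then symplectic and nonspin, with $(b^+,b^-)=(2n-1,9n+2)$. Let
\[ X_{n,m}=Y(n)\,\#\,(m-9n-2)\,\CPb . \]
It is homeomorphic to $(2n-1)\CP\#\,m\CPb$. By the computations above and \eqref{eq:blowup} it has $q\neq0$, whereas the connected sum has $q=0$.

(iii) For odd $n\geq3$, the surfaces $E(n)$ and $E(n)_2$ are nonspin and have the same Betti numbers. The first has $q\neq0$ and the second has $q=0$.

(ii) Similarly, $E(2n)$ has $q\neq0$, while $n\K\#(n-1)(S^2\times S^2)$ has $q=0$. Now let $n\geq3$. The K3 surface contains two disjoint nuclei, whose tori $T$ and $T'$ are the fibers of two different elliptic fibrations \cite{GM}. Summing along fibers of the outer two surfaces, we form
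\[ Z_n=E(2)\,\#_T\,\K\,\#_{T'}\,E(2n-4). \]
This manifold is simply-connected, spin and symplectic \cite{GompfSum}, and it is homeomorphic to $E(2n)$. It has two descriptions:
\[ Z_n=E(4)\,\#_{T'}\,E(2n-4)=E(2)\,\#_T\,E(2n-2). \]
In the first, $T$ is the fiber of $E(4)$. In the second, $T'$ is the fiber of $E(2n-2)$.

The sections of the two nuclei join sections of the outer surfaces to give disjoint spheres $S,S'\subset Z_n$, with $S\cdot T=S'\cdot T'=1$ and $S\cdot T'=S'\cdot T=0$. Let $w\in W(Z_n)$ be in the span of $S,S',T,T'$, and suppose it is odd on at least one of $T$ and $T'$. Cut $Z_n$ along the neck of such a torus. Since $w$ vanishes on the rim tori, it extends over the two summands. After adding multiples of that torus, the extensions lie in the sets $W$ of the summands. By \eqref{eq:En} and \eqref{eq:sum},
\begin{equation}\label{eq:Zn}
q_{Z_n}(w)=(w\cdot T)(w\cdot T') \bmod 2 .
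\end{equation}

Choose integers $a$ and $b$ so that the classes
\[ u=S+aT,\qquad v=S'+bT'+nT \]
both have square congruent to $2n$ mod $4$. Since $u\cdot v=n$, the same is true of $u+v$. So all three classes lie in $W(Z_n)$, and \eqref{eq:Zn} gives
\[ q_{Z_n}(u)=q_{Z_n}(v)=0,\qquad q_{Z_n}(u+v)=1 . \]
Thus $q_{Z_n}$ is not the restriction of a linear function. Both $0$ and $q_{E(2n)}$ are such restrictions, the latter by \eqref{eq:En}. So $Z_n$ is equivalent to neither of the other two manifolds.
\end{proof}

\subsection{Corks} \

Any two homeomorphic simply-connected $4$--manifolds differ by a cork twist. For instance, twisting the Akbulut cork turns $\K\#\CPb$ into $3\CP\#20\CPb$; see \cite{Akbulut} and \cite[Section~9.3]{GS}. The infinite order corks of Gompf \cite{GompfCorks} are twisted instead by Dehn twists along tori in their boundaries. Theorem~A separates these two operations.

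\begin{corollary}\label{cor:cork}
The twist of the Akbulut cork cannot be realized, relative to the boundary, by a sequence of torus surgeries in its interior passing through homology balls. Moreover, no pair of manifolds in Theorem~A is related by a cork twist whose gluing map is a product of Dehn twists along tori.
\end{corollary}

\begin{proof}
Every torus in a homology ball is nullhomologous. So such a sequence would give $\K\#\CPb\sim3\CP\#20\CPb$, contradicting Theorem~A.

Cutting along a $3$--manifold $Y$ and regluing by a Dehn twist along a torus $T\subset Y$ is a surgery along $T$ \cite{GompfCorks}. If $Y$ bounds a cork, then $H_2(Y)=0$, so $T$ is nullhomologous. We can perform the twists in a product one at a time, in parallel copies of $Y$. The two manifolds would then be related by $\sim$, again contradicting Theorem~A.
\end{proof}

\end{document}
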